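\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb, amsthm, amsmath, amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ini}{in}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fc}{\mathfrak{c}}

\title[Laws of abelian-by-nilpotent groups]{Noetherianity up to endomorphisms and the laws of abelian-by-nilpotent groups}
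\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $p$ be a prime. We construct an infinite independent system of laws for $p$-groups which are extensions of an elementary abelian group by a group of nilpotency class two. Thus the finite basis problem has a negative answer for abelian-by-nilpotent groups and for soluble groups of derived length three, and Cohen's theorem on metabelian groups is sharp. More precisely, for a variety $\fW$ of class at most two, all subvarieties of $\fA_m\fW$ are finitely based if and only if $m$ is coprime to the commutator exponent of $\fW$. We also show that the coordinate ring of infinite alternating matrices is not Noetherian up to the general linear group in any positive characteristic. The proof in the coprime case uses a theorem of Li--Peng--Yuan on Noetherianity up to symmetry.
\end{abstract}

\maketitle

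\section{Introduction}

\subsection{Motivation}

Let $F$ be a free group of countably infinite rank. Varieties of groups correspond to fully invariant subgroups of $F$; see \cite{Neu}. A variety is \textit{finitely based} if it can be defined by finitely many laws, and \textit{hereditarily finitely based} if this holds for all its subvarieties. We write $\fN_c$ for the variety of nilpotent groups of class at most $c$, $\fB_n$ for that of groups of exponent dividing $n$, and $\fA_m$ for that of abelian groups of exponent dividing $m$, with $\fA = \fA_0$. The product $\mathfrak{UV}$ consists of the groups having a normal subgroup in $\mathfrak{U}$ with quotient in $\mathfrak{V}$.

Lyndon \cite{Ly} proved that $\fN_c$ is hereditarily finitely based, and Cohen \cite{Co} proved the same for the metabelian variety $\fA^2$. It was for this purpose that Cohen discovered the Noetherianity of infinite polynomial rings up to symmetry. His result was extended to $\fN_c\fA$ by Krasil'nikov \cite{Kr}. For products in the opposite order, Brady--Bryce--Cossey \cite{BBC} treated $\fA_m(\fN_2 \cap \fB_n)$ with $m$ and $n$ coprime, and Bryant--Krasil'nikov \cite{BK} treated $(\fN_2 \cap \fB_m)(\fN_2 \cap \fB_n)$ under the same assumption.

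Varieties without a finite basis were found in 1970 by Ol'shanskii \cite{Ol}, Adian \cite{Ad} and Vaughan-Lee \cite{VL70}, and Newman \cite{New} gave examples consisting of $p$-groups for every $p$. The examples of Vaughan-Lee lie in $\fN_2\fN_2 \subseteq \fA^4$. Two cases lie between these positive and negative results. Does every abelian-by-nilpotent group have a finite basis for its laws? Does every soluble group of derived length three? To the best of our knowledge both questions have remained open; we refer to \cite{GK03} for a survey of the finite basis problem.

In this paper we answer both questions negatively, already in the smallest case $\fA\fN_2$. Our complementary positive result uses a version of Cohen's Noetherianity theorem given by Li--Peng--Yuan \cite{LPY}.

\subsection{Main results}

Let $\fW \subseteq \fN_2$ be a variety, and let $G$ be its free group of countably infinite rank. The \textit{commutator exponent} $e(\fW)$ is the exponent of $G'$, taken to be $0$ if it is infinite. For example, $e(\fN_2 \cap \fB_p) = p$ for an odd prime $p$, and $e(\fN_2 \cap \fB_4) = 2$. Put $\Omega = \{2, 3, 4, \ldots\}$.

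\begin{theorem} \label{main 1}
Let $p$ be a prime. There are group words $w_r$, $r \in \Omega$, with the following property. For every variety $\fW \subseteq \fN_2$ such that $p$ divides $e(\fW)$ and every subset $\Sigma \subseteq \Omega$, some group in $\fA_p\fW$ satisfies the law $w_r = 1$ exactly when $r \in \Sigma$.

Consequently, $\fA_p\fW$ has $2^{\aleph_0}$ subvarieties, and the subvariety defined by any infinite set of the words $w_r$ is not finitely based. In particular, $\fA\fN_2$ and $\fA^3$ are not hereditarily finitely based.
\end{theorem}

\begin{remark}
With $\fW = \fN_2 \cap \fB_p$ for odd $p$, and $\fW = \fN_2 \cap \fB_4$ for $p = 2$, these groups are locally finite of exponent dividing $p^2$ and $8$ respectively.
\end{remark}

The divisibility condition in Theorem \ref{main 1} is the only obstruction.

\begin{theorem} \label{main 2}
Let $\fW \subseteq \fN_2$ be a variety and let $m \geqslant 0$. Then $\fA_m\fW$ is hereditarily finitely based if and only if $\gcd(m, e(\fW)) = 1$.
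\end{theorem}

\begin{remark}
The if direction is due to Cohen \cite{Co} when $e(\fW) = 1$, and to Brady--Bryce--Cossey \cite{BBC} when $m$ is coprime to the exponent of $\fW$ itself.
\end{remark}

An \textit{outer commutator word} is a word obtained from distinct variables by forming commutators, each variable being used once. Its \textit{weight} is the number of variables. Together with Krasil'nikov's theorem, Theorem \ref{main 1} settles the problem for all varieties defined by such a word.

\begin{corollary} \label{main corollary}
The variety defined by an outer commutator word $w$ is hereditarily finitely based if and only if $w$ has no subcommutator $[u, v]$ in which $u$ and $v$ both have weight at least three. In particular, for $c, d, l \geqslant 1$, the variety $\fN_c\fN_d$ is hereditarily finitely based if and only if $d = 1$, and $\fA^l$ is so if and only if $l \leqslant 2$.
\end{corollary}

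Theorem \ref{main 1} comes from the first part of the following statement about commutative rings. Here $k^{(\infty)}$ is a vector space of countably infinite dimension over $k$.

\begin{theorem} \label{main 3}
Let $p$ be a prime. The poset of subsets of $\Omega$ embeds in each of the following posets:
\begin{enumerate}
\item the ideals of the group algebra $\F_p[\Lambda^2 \F_p^{(\infty)}]$ which are invariant under all endomorphisms of $\F_p^{(\infty)}$;
\item the ideals of the polynomial ring $\Sym(\Lambda^2 k^{(\infty)})$ which are invariant under all endomorphisms of $k^{(\infty)}$, where $k$ is any field of characteristic $p$.
\end{enumerate}
In particular, neither ring is Noetherian up to the action of the general linear group.
\end{theorem}

\begin{remark}
In characteristic zero the ring in (2) is Noetherian up to this action, by Nagpal--Sam--Snowden \cite{NSS}. The failure in characteristic two is due to Ganapathy \cite{Ga1}; see also the earlier work of Vaughan-Lee \cite{VL75} on Lie algebras. In \cite{Ga2} Ganapathy found other non-Noetherian algebras of this kind in every positive characteristic. We know of no earlier proof of (1) for any $p$, or of (2) for odd $p$.
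\end{remark}

\subsection{Questions}

Our positive result uses the normal form of an alternating bilinear form, and so it is limited to class two.

\begin{question}
Is $\fA_m(\fN_c \cap \fB_n)$ hereditarily finitely based whenever $c \geqslant 3$ and $m, n$ are coprime?
\end{question}

By Zorn's lemma, each variety without a finite basis contains a minimal one.

\begin{question}
What are the minimal subvarieties of $\fA_p\fN_2$ without a finite basis?
\end{question}

\subsection{The strategy}

The idea of \cite{LPY} is to identify a ring carrying a large symmetry group with a sheaf of rings on a category of finite objects, and to decide chain conditions on that side. Lemma \ref{dictionary} is an elementary analogue of this identification.

For Theorem \ref{main 3} we work with functors on free abelian groups $V$ of finite rank, so that invariant ideals become subfunctors. We construct functors of torsion-free rings $A \subseteq B$, where $A(V)$ is a quotient of $\Z_{(p)}[\Lambda^2 V]$, with two properties. First, $B(V)$ maps onto $\bigoplus_r \Lambda^{2r}(V/pV)$ in such a way that every element of the group $\Lambda^2 V$ goes to $1$. Second, $pB \subseteq A$. Then $pB \cong B$ is an ideal of $A$ with an infinite direct sum as a quotient. The second property is proved by a descending induction on degree, which is possible only in finite rank. The comparison of a finitely generated algebra with a larger ring of symmetric tensors also appears in \cite{Ga2}, where the link between them is the Frobenius map. The examples in \cite{Ga1, Ga2} guided our construction.

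For Theorem \ref{main 2} we index free generators by rational numbers and reduce to the theorem of \cite{LPY} on Noetherianity up to $\Aut(\Q, \leqslant)$. The use of relation modules and leading terms goes back to \cite{Co}, and the use of normal forms for coprime groups of class two goes back to \cite{BBC, BK}.

\subsection{Organization}

Section 2 collects preliminary facts. Section 3 studies the rings $A$ and $B$ and proves Theorem \ref{main 3}. Theorem \ref{main 1} and Corollary \ref{main corollary} are proved in Section 4, and Theorem \ref{main 2} in Section 5.

We work with left modules, and $[g, h] = ghg^{-1}h^{-1}$. An element $\omega$ of an additive group is written $[\omega]$ when it is regarded as an element of the group ring.

\section{Preliminaries}

Let $V_\infty = F/F'$, with basis $v_1, v_2, \ldots$, and let $V_n$ be the span of $v_1, \ldots, v_n$. Let $R$ be a functor from free abelian groups to commutative rings. Since $V_n$ is a retract of $V_\infty$, the ring $R(V_n)$ is a subring of $R(V_\infty)$. We assume that $R(V_\infty)$ is the union of these subrings. An \textit{ideal of the functor $R$} is a family of ideals $I(V) \subseteq R(V)$, for $V$ of finite rank, such that $R(\varphi) I(V) \subseteq I(W)$ for every linear map $\varphi: V \to W$.

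The next lemma plays the role of \cite[Theorem 2.2]{LPY}. Because projections are available, it is elementary and needs no sheaf condition.

\begin{lemma} \label{dictionary}
The map $I \mapsto I_\infty = \bigcup_n I(V_n)$ is an isomorphism from the poset of ideals of the functor $R$ to the poset of ideals of $R(V_\infty)$ invariant under all endomorphisms of $V_\infty$. Moreover, $I_\infty \cap R(V_n) = I(V_n)$. The same holds for functors on vector spaces over a field.
\end{lemma}

\begin{proof}
An endomorphism of $V_\infty$ maps each $V_n$ into some $V_{n'}$, so $I_\infty$ is invariant. If $u \in I(V_{n'}) \cap R(V_n)$ with $n' \geqslant n$, then the projection $V_{n'} \to V_n$ fixes $u$, so $u \in I(V_n)$. Conversely, every linear map $V_n \to V_{n'}$ extends to an endomorphism of $V_\infty$. Hence the intersections of an invariant ideal with the rings $R(V_n)$ define an ideal of the functor.
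\end{proof}

Recall that the commutator map gives a natural isomorphism $\Lambda^2 V_\infty \cong F'/\gamma_3 F$, where $\gamma_i$ denotes the terms of the lower central series.

\begin{lemma} \label{commutator subgroup}
Let $G$ be the free group of countably infinite rank in a variety $\fW \subseteq \fN_2$. The kernel of the natural surjection $\Lambda^2 V_\infty \to G'$ is $e(\fW) \Lambda^2 V_\infty$.
\end{lemma}

\begin{proof}
The kernel is invariant under endomorphisms of $V_\infty$. Suppose that one of its elements has coefficient $c$ at $v_i \wedge v_j$. Sending $v_i, v_j$ to arbitrary vectors $a, b$, and the other basis vectors to zero, shows that the kernel contains $c(a \wedge b)$. Thus the kernel is $e\Lambda^2 V_\infty$ for some $e \geqslant 0$, and necessarily $e = e(\fW)$.
\end{proof}

Let $\Gamma = \Aut(\Q, \leqslant)$. A $\Gamma$-module is \textit{discrete} if each of its elements is fixed by the pointwise stabilizer of a finite subset of $\Q$. The following is \cite[Theorem 1.3]{LPY}, in the form with several families of variables given in Section 5.2 of that paper. It rests on a theorem of Nagel--R\"omer \cite[Theorem 6.15]{NR}.

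\begin{theorem} \label{LPY}
Let $k$ be a commutative Noetherian ring, and let $\Gamma$ act on $k[X_{i,s} \mid 1 \leqslant i \leqslant n, \, s \in \Q]$ through the second index. Then finitely generated discrete modules over the corresponding skew group ring are Noetherian.
\end{theorem}

\section{Invariant ideals attached to the exterior square}

In this section $p$ is a fixed prime, $O = \Z_{(p)}$ is the localization of $\Z$ at $p$, and $V$ is a free abelian group of finite rank.

\subsection{Three functors of rings}

Let
\[
E = E(V) = \bigoplus_{j \geqslant 0} \Lambda^{2j}(V) \otimes O, \qquad D = D(V) = E^{\otimes (p+1)},
\]
where $\Lambda^{2j}$ is placed in degree $j$. These are commutative graded $O$-algebras, free of finite rank as $O$-modules. For $x \in D \otimes \Q$ we write $x^{[j]} = x^j/j!$.

For $a, b \in V$, put
\[
z(a, b) = \sum_{i=1}^{p+1} 1 \otimes \cdots \otimes (a \wedge b) \otimes \cdots \otimes 1 \in D,
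\]
with $a \wedge b$ in position $i$. This is an alternating bilinear function of $a$ and $b$. Each summand has square zero, so $z(a,b)^{[j]}$ is the $j$-th elementary symmetric function of the $p+1$ summands. In particular it lies in $D$, and
\begin{equation} \label{vanishing}
z(a, b)^{[p+2]} = 0.
\end{equation}
Put $y(a, b) = z(a, b)^{[p]}$.

The exponential series defines a homomorphism from $\Lambda^2 V$ to the units of $E \otimes \Q$. Its values lie in $E$, since $\exp(a \wedge b) = 1 + a \wedge b$. We obtain an $O$-algebra homomorphism
\[
\theta: O[\Lambda^2 V] \longrightarrow D, \qquad [\omega] \mapsto \exp(\omega)^{\otimes (p+1)},
\]
which satisfies
\begin{equation} \label{theta}
\theta[a \wedge b] = \sum_{j=0}^{p+1} z(a,b)^{[j]}.
\end{equation}

\begin{definition}
Let $A = A(V)$ be the image of $\theta$. Let $C = C(V)$ be the $O$-subalgebra of $D$ generated by all $z(a,b)$, and let $B = B(V)$ be the $O$-subalgebra generated by all $z(a,b)$ and $y(a,b)$.
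\end{definition}

All three are functorial in $V$, and $B$ and $C$ are graded. For $z = z(a,b)$ we have $z^{[j]} \in C$ when $j < p$, and $z^{[p+1]} = z \cdot y(a,b)/(p+1)$. Hence every $z^{[j]}$ lies in $B$, and $A \subseteq B$ by \eqref{theta}.

\begin{lemma} \label{conductor}
Let $\fc$ be the ideal of $C$ generated by the elements $z(a,b)z(a,c)$ with $a, b, c \in V$. Then $\fc$ is an ideal of $B$.
\end{lemma}

\begin{proof}
Take $a, a_1, a_2, b, b_1, b_2 \in V$ and put $z = z(a,b)$. By \eqref{vanishing},
\[
z(a + s_1a_1 + s_2a_2, \; b + t_1b_1 + t_2b_2)^{[p+2]} = 0
\]
for all integers $s_i, t_j$. The left side is a polynomial in these integers with coefficients in $D \otimes \Q$, so all its coefficients vanish. The coefficient of $s_1s_2t_1t_2$ gives
\begin{align*}
0 = {} & y(a,b) \bigl( z(a_1,b_1)z(a_2,b_2) + z(a_1,b_2)z(a_2,b_1) \bigr) \\
& + z^{[p-1]} \sum_{i,j \in \{1,2\}} z(a_i,b) \, z(a,b_j) \, z(a_{3-i},b_{3-j}) \\
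& + z^{[p-2]} \, z(a_1,b) \, z(a_2,b) \, z(a,b_1) \, z(a,b_2).
\end{align*}
Each term in the second line is a $C$-multiple of some $z(a,b)z(a,b_j)$, and the third line is a $C$-multiple of $z(a,b_1)z(a,b_2)$. Hence the expression in the first line lies in $\fc$. Taking $a_1 = b_1 = c$, we find that $y(a,b) z(c,b_2) z(c,a_2) \in \fc$. Thus $y(a,b)\fc \subseteq \fc$.
\end{proof}

Fix a basis $v_1, \ldots, v_n$ of $V$. From now on $I$ and $J$ denote subsets of $\{1, \ldots, n\}$ of even size. For $I = \{i_1 < \cdots < i_{2r}\}$, put
\[
v_I = v_{i_1} \wedge \cdots \wedge v_{i_{2r}}, \quad z_I = \prod_{j=1}^r z(v_{i_{2j-1}}, v_{i_{2j}}), \quad y_I = \prod_{j=1}^r y(v_{i_{2j-1}}, v_{i_{2j}}).
\]

\begin{lemma} \label{spanning}
The $O$-module $B/C$ is spanned by the elements $y_Iz_J$ with $I \neq \emptyset$, and $pB \subseteq C$.
\end{lemma}

\begin{proof}
We claim that both $z$ and $y$ induce biadditive maps $\beta: V \times V \to B/\fc$ satisfying $\beta(a,a) = 0$ and $\beta(a,b)\beta(a,c) = 0$. For $z$ this holds by definition. For $y$ we have $y(a,a) = 0$ and
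\[
y(a, b+c) - y(a,b) - y(a,c) = \sum_{0 < i < p} z(a,b)^{[i]} z(a,c)^{[p-i]} \in \fc,
\]
and similarly in the first variable. Moreover $y(a,b)y(a,c) = 0$, because $2p > p+1$ forces each term of this product to contain $a$ twice in some tensor factor. This proves the claim.

For such a map $\beta$, the multiadditive function $\prod_{j=1}^r \beta(a_{2j-1}, a_{2j})$ vanishes whenever two of its arguments coincide, so it factors through $\Lambda^{2r} V$. Therefore $B/\fc$ is spanned by the elements $y_Iz_J$. Since $\fc \subseteq C$ and $z_J \in C$, the first statement follows. Finally,
\[
p \, y(a,b) = z(a,b)^p/(p-1)! \in \fc,
\]
so $p \, y_Iz_J \in \fc \subseteq C$ for $I \neq \emptyset$ by Lemma \ref{conductor}.
\end{proof}

\subsection{The image of the group ring}

Let $\bar{E} = E/pE$. Let $\tau$ be the cyclic permutation of the factors of $\bar{E}^{\otimes p}$, and let $T$ be the ring of $\tau$-invariants. The \textit{norms} $(1 + \tau + \cdots + \tau^{p-1})x$ form an ideal of $T$. We recall a standard description of the quotient.

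If $\{e_i\}$ is a basis of $\bar{E}$, then $T$ has a basis consisting of the tensors $e_i^{\otimes p}$ and the sums over free $\tau$-orbits of basis tensors. These orbit sums span the norms. For $x = \sum c_ie_i$ with $c_i \in \F_p$, we have $x^{\otimes p} \equiv \sum c_i e_i^{\otimes p}$ modulo norms. Hence there is a unique linear map
\[
\nu: T \longrightarrow \bar{E}
\]
which kills norms and satisfies $\nu(x^{\otimes p}) = x$ for all $x$. This characterization shows that $\nu$ is a ring homomorphism, natural in $V$.

The image of $B$ in $D/pD$ lies in $T \otimes \bar{E}$. We define two natural ring homomorphisms
\[
\alpha, \pi: B \longrightarrow \bar{E} \otimes \bar{E}.
\]
The map $\alpha$ is induced by $\nu \otimes \mathrm{id}$. The map $\pi$ is induced by applying the projection $\bar{E} \to \F_p$ onto degree zero to each of the first $p-1$ tensor factors. Then $\pi$ preserves degrees, and
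\begin{equation} \label{agree}
\alpha(\theta[\omega]) = \exp(\omega) \otimes \exp(\omega) = \pi(\theta[\omega]).
\end{equation}
For $\omega = a \wedge b$, the first $p$ summands of $z(a,b)$ add up to a norm tensored with $1$, and $y(a,b) - \omega^{\otimes p} \otimes 1$ is a norm tensored with $\omega$. Thus
\begin{equation} \label{alpha}
\alpha(z(a,b)) = 1 \otimes (a \wedge b), \qquad \alpha(y(a,b)) = (a \wedge b) \otimes 1.
\end{equation}

\begin{proposition} \label{equalizer}
We have $A = \{ x \in B \mid \alpha(x) = \pi(x) \}$. In particular, $pB \subseteq A$.
\end{proposition}

\begin{proof}
By \eqref{agree}, $\alpha$ and $\pi$ agree on $A$. For the converse, we first show that every $x \in B_{\geqslant d}$ is congruent modulo the additive subgroup $A$ to a sum
\begin{equation} \label{digits}
\sum_{I \neq \emptyset, \, J} c_{IJ} \, y_Iz_J, \qquad c_{IJ} \in \{0, 1, \ldots, p-1\},
\end{equation}
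in which only terms of degree at least $d$ occur. Since $V$ has finite rank, $B_{\geqslant d} = 0$ for large $d$, and we may use descending induction on $d$.

By Lemma \ref{spanning}, the component of $x$ of degree $d$ equals $c + s$, where $c \in C$ has degree $d$ and $s$ is a sum \eqref{digits} with all terms of degree $d$. Write $c$ as a homogeneous polynomial of degree $d$ in elements $z(a,b)$, and replace each $z(a,b)$ by $\theta[a \wedge b] - 1$. By \eqref{theta}, this gives an element $c' \in A$ with $c' - c \in B_{\geqslant d+1}$. The induction hypothesis applies to $x - c' - s \in B_{\geqslant d+1}$. The sum it provides has no term in common with $s$, so adding $s$ to it completes the induction.

Now suppose that $\alpha(x) = \pi(x)$. Then $\alpha - \pi$ kills the corresponding sum \eqref{digits}. By \eqref{alpha}, $\alpha(y_Iz_J) = v_I \otimes v_J$, which has degree $(|I| + |J|)/2$. On the other hand, $\pi(y_Iz_J)$ is homogeneous of degree $(p|I| + |J|)/2$, which is strictly larger. If some $c_{IJ}$ is nonzero, let $2d$ be the least value of $|I| + |J|$ for which this happens. Taking components of degree $d$ gives
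\[
\sum_{|I| + |J| = 2d} c_{IJ} \, v_I \otimes v_J = 0
\]
in $\bar{E} \otimes \bar{E}$, contrary to the linear independence of these tensors. Hence all $c_{IJ}$ vanish, and $x \in A$.
\end{proof}

\begin{example}
Let $V$ have rank two and put $z = z(v_1, v_2)$. Then $B$ has basis $z^{[0]}, \ldots, z^{[p+1]}$, and $A$ is spanned by the elements $\sum_j t^j z^{[j]}$ with $t \in \Z$. The proposition says that $\sum_j c_j z^{[j]}$ lies in $A$ exactly when $c_p \equiv c_1$ and $c_{p+1} \equiv c_2$ modulo $p$. These are the congruences imposed by Fermat's little theorem.
\end{example}

\subsection{Non-Noetherian results}

\begin{proof}[Proof of Theorem \ref{main 3}(1)]
Let $\sigma$ be the automorphism of $\bar{E}$ which acts by $(-1)^j$ in degree $j$. Let $\chi: B \to \bar{E}$ be the composite of $\alpha$ with the map $x \otimes x' \mapsto x\sigma(x')$. This is a natural ring homomorphism. By \eqref{agree} and \eqref{alpha},
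\[
\chi(\theta[\omega]) = \exp(\omega)\exp(-\omega) = 1, \qquad \chi(z(a,b)) = -a \wedge b, \qquad \chi(y_I) = v_I.
\]

Consider the ideal $\mathfrak{a}(V) = \theta^{-1}(pB)$ of $O[\Lambda^2 V]$. Since $B$ is torsion-free, we can define a natural $O$-linear map
\[
\delta: \mathfrak{a}(V) \longrightarrow \bar{E}(V), \qquad \delta(u) = \chi(\theta(u)/p).
\]
It satisfies $\delta([\omega]u) = \delta(u)$ for all $\omega \in \Lambda^2 V$. Hence, for each $\Sigma \subseteq \Omega$,
\[
I_\Sigma(V) = \Bigl\{ u \in \mathfrak{a}(V) \Bigm| \delta(u) \in \bigoplus_{r \in \Sigma \cup \{0,1\}} \Lambda^{2r}(V/pV) \Bigr\}
\]
defines an ideal of the functor $V \mapsto O[\Lambda^2 V]$. It increases with $\Sigma$.

We have $\delta(p) = 1$. By \eqref{theta},
\[
\theta([pa \wedge b] - 1) = \sum_{j \geqslant 1} p^j z(a,b)^{[j]},
\]
so $[pa \wedge b] - 1$ lies in $\mathfrak{a}(V)$ and its image under $\delta$ is $-a \wedge b$. The elements $p$ and $[pa \wedge b] - 1$ generate the kernel of $O[\Lambda^2 V] \to \F_p[\Lambda^2(V/pV)]$, so this kernel is contained in $I_\Sigma(V)$. By Lemma \ref{dictionary}, $(I_\Sigma)_\infty$ is therefore the preimage of an ideal
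\[
\bar{I}_\Sigma \subseteq \F_p[\Lambda^2(V_\infty/pV_\infty)]
\]
which is invariant under all endomorphisms of $V_\infty$. Every endomorphism of $V_\infty/pV_\infty = \F_p^{(\infty)}$ lifts to $V_\infty$, so $\bar{I}_\Sigma$ is invariant under these as well.

For $r \in \Omega$, Proposition \ref{equalizer} provides an element $u_r \in O[\Lambda^2 V_{2r}]$ such that $\theta(u_r) = p \, y_{\{1, \ldots, 2r\}}$. Then $\delta(u_r) = v_1 \wedge \cdots \wedge v_{2r} \neq 0$. Writing $\bar{u}_r$ for the image of $u_r$ in $\F_p[\Lambda^2 \F_p^{(\infty)}]$, we conclude from Lemma \ref{dictionary} that
\begin{equation} \label{membership}
\bar{u}_r \in \bar{I}_\Sigma \quad \Longleftrightarrow \quad r \in \Sigma.
\end{equation}
Thus $\Sigma \mapsto \bar{I}_\Sigma$ is an embedding of posets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main 3}(2)]
Let $\eta: \Sym(\Lambda^2 V) \otimes O \to C$ be the surjection sending $a \wedge b$ to $z(a,b)$. Let $C_+$ be the part of $C$ of positive degree, and put
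\[
\mathfrak{b}_\Sigma = C_+B + pB + \sum_{r \in \Sigma \cup \{0\}} B_{pr}.
\]
This is a $C$-submodule of $B$ containing $1$. Hence $J_\Sigma(V) = \eta^{-1}(p\mathfrak{b}_\Sigma)$ is an ideal containing $p$.

By Lemma \ref{spanning}, there is $f_r \in \Sym(\Lambda^2 V_{2r}) \otimes O$ with $\eta(f_r) = p \, y_{\{1, \ldots, 2r\}}$. If $r \in \Sigma$, then $f_r \in J_\Sigma(V_{2r})$. For the converse, compose $\alpha$ with the projection of the second tensor factor onto degree zero. By \eqref{alpha}, the resulting homomorphism $B \to \bar{E}$ kills each $z(a,b)$ and sends $y(a,b)$ to $a \wedge b$. It therefore maps $\mathfrak{b}_\Sigma$ into the degrees in $\Sigma \cup \{0\}$, while it sends $y_{\{1, \ldots, 2r\}}$ to a nonzero element of degree $r$. So $f_r \in J_\Sigma(V_{2r})$ if and only if $r \in \Sigma$. This remains true after reducing modulo $p$ and extending scalars from $\F_p$ to $k$.

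It remains to check that the resulting ideals are preserved by $k$-linear maps. Choose a polynomial ring $O'$ over $O$, possibly in infinitely many variables, which surjects onto $k$. An $O'$-linear map $V \otimes O' \to W \otimes O'$ induces a graded homomorphism $D(V) \otimes O' \to D(W) \otimes O'$. It sends $z(a,b)$ to a sum $\sum_{i=1}^l t_i z(a_i, b_i)$ with $t_i \in O'$ and $a_i, b_i \in W$. Consequently it sends $y(a,b)$ to
\[
\sum_{j_1 + \cdots + j_l = p} \; \prod_{i=1}^l t_i^{j_i} z(a_i, b_i)^{[j_i]} \in B(W) \otimes O'.
\]
Thus it preserves $C \otimes O'$ and $B \otimes O'$, hence $\mathfrak{b}_\Sigma \otimes O'$. As $O'$ is free over $O$, it also preserves $J_\Sigma \otimes O'$. Every $k$-linear map lifts to $O'$, so we obtain an ideal of the functor $\Sym \Lambda^2$ on $k$-vector spaces. Lemma \ref{dictionary} finishes the proof.
\end{proof}

\section{Varieties without a finite basis}

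Let $x_1, x_2, \ldots$ be free generators of $F$ lifting $v_1, v_2, \ldots$. For $r \in \Omega$, write the image of $u_r$ in $\F_p[\Lambda^2 V_{2r}]$ as $[\omega_1] + \cdots + [\omega_l]$, with repetitions allowed. Choose a product $c_j$ of commutators in $x_1, \ldots, x_{2r}$ which represents $\omega_j$ in $F'/\gamma_3F$. With three further variables $t_1, t_2, t_3$, define
\[
w_r = \prod_{j=1}^l c_j \, [t_1, [t_2, t_3]] \, c_j^{-1}.
\]

\begin{proof}[Proof of Theorem \ref{main 1}]
Let $G$ be the free group of $\fW$ on the images $g_1, g_2, \ldots$ of $x_1, x_2, \ldots$. Since $p$ divides $e(\fW)$, Lemma \ref{commutator subgroup} gives a surjection $\F_p[G'] \to \F_p[\Lambda^2 \F_p^{(\infty)}]$. Let $\tilde{I}$ be the preimage of $\bar{I}_\Sigma$. The subgroup $G'$ is central, so $\F_p[G]\tilde{I}$ is a two-sided ideal. Put
\[
M = \F_p[G] / \F_p[G]\tilde{I}, \qquad K_\Sigma = M \rtimes G.
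\]
Then $K_\Sigma \in \fA_p\fW$. As a $G'$-module, $M$ is a direct sum of copies of $\F_p[G']/\tilde{I}$, one for each coset of $G'$ in $G$. In particular, $M$ is a module over $\F_p[\Lambda^2 \F_p^{(\infty)}]/\bar{I}_\Sigma$.

Substitute arbitrary elements of $K_\Sigma$ for the variables of $w_r$. Since $G$ has class at most two, the value $\mu$ of $[t_1, [t_2, t_3]]$ lies in $M$. Choose an endomorphism $\varphi$ of $V_\infty$ such that $\varphi(v_i)$ and the value of $x_i$ have the same image in $G/G'$ for $i \leqslant 2r$. The value of $c_j$ acts on $M$ by conjugation through its image in $G$, which is the class of $(\Lambda^2\varphi)(\omega_j)$ in $G'$. In additive notation, the value of $w_r$ is therefore
\[
\varphi(\bar{u}_r) \cdot \mu \in M.
\]
If $r \in \Sigma$, then $\varphi(\bar{u}_r) \in \bar{I}_\Sigma$ by \eqref{membership} and invariance. So $w_r = 1$ is a law of $K_\Sigma$.

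If $r \notin \Sigma$, substitute $g_i$ for $x_i$, the elements $g_1, g_2$ for $t_1, t_2$, and the class of $1 \in \F_p[G]$ in $M$ for $t_3$. The value of $w_r$ is then
\[
\bar{u}_r \cdot (g_1g_2 - g_1 - g_2 + 1) \in M.
\]
The elements $g_1g_2$, $g_1$ and $g_2$ lie outside $G'$. Hence the component of this value at the coset $G'$ is the class of $\bar{u}_r$, which is nonzero by \eqref{membership}. This proves the first statement.

It follows that the subvarieties of $\fA_p\fW$ defined by the sets $\{w_r \mid r \in \Sigma\}$ are pairwise distinct. If the one attached to an infinite set $\Sigma$ had a finite basis, that basis would follow from the laws of $\fA_p\fW$ and finitely many $w_r$ with $r \in \Sigma$. A finite subset of $\Sigma$ would then define the same subvariety, which is impossible. Finally, $\fA_p\fN_2 \subseteq \fA\fN_2 \subseteq \fA^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main corollary}]
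Write $w(F)$ for the verbal subgroup of $w$. For words $u$ and $v$ in disjoint sets of variables, the verbal subgroup of $[u,v]$ is $[u(F), v(F)]$. If $w$ has a subcommutator $[u,v]$ with both weights at least three, then $w(F) \subseteq [\gamma_3F, \gamma_3F]$. The variety of $w$ then contains $\fA\fN_2$, and Theorem \ref{main 1} applies.

Suppose that there is no such subcommutator. We show by induction on the weight that $w(F) \supseteq \gamma_j(F')$ for some $j$. If the weight is at most two, then $w(F) \supseteq F'$. Otherwise $w$ is the commutator, in some order, of words $u$ and $v$ with $v$ of weight at most two. By induction $u(F) \supseteq \gamma_j(F')$ for some $j$, and so $w(F) \supseteq \gamma_{j+1}(F')$. Thus the variety of $w$ lies in some $\fN_c\fA$, and every subvariety of $\fN_c\fA$ is finitely based by \cite{Kr}.
\end{proof}

\begin{remark}
Take $G = F/\gamma_3F$. The ideals $\F_p[G]\tilde{I}$ above are fully invariant and pairwise distinct. So $\F_p[G]$ fails the ascending chain condition on fully invariant ideals, although $G$ satisfies it on fully invariant subgroups by \cite{Ly}. A relatively free group with this behavior in characteristic two was constructed by Gupta--Krasil'nikov \cite{GK99}, answering a question of Plotkin and Vovsi.
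\end{remark}

The construction also works for Lie algebras. In characteristic two, abelian-by-nilpotent varieties of Lie algebras without a finite basis were found in \cite{VL75}.

\begin{corollary}
Over any field $k$ of positive characteristic, the variety of Lie algebras which are extensions of an abelian ideal by an algebra of class at most two contains an infinite independent system of identities.
\end{corollary}

\begin{proof}
Let $L = k^{(\infty)} \oplus \Lambda^2 k^{(\infty)}$ be the free nilpotent Lie algebra of class two. Its enveloping algebra $U$ is free over the central subalgebra $\Sym(\Lambda^2 k^{(\infty)})$ on the ordered monomials in the $v_i$. Let $J_\Sigma \subseteq \Sym(\Lambda^2 k^{(\infty)})$ and $f_r$ be the ideal and the polynomials obtained in the proof of Theorem \ref{main 3}(2), and put $M = U/UJ_\Sigma$.

Substitute $\mathrm{ad}[x_i, x_j]$ for $v_i \wedge v_j$ in $f_r$, ordering the factors of each monomial arbitrarily, and apply the resulting operator to $[t_1, [t_2, t_3]]$. Every value of this Lie polynomial in $M \rtimes L$ has the form $\varphi(f_r)\mu$, with $\varphi$ an endomorphism of $k^{(\infty)}$ and $\mu \in M$. One of its values is the class of $f_rv_1v_2$. Hence it is an identity of $M \rtimes L$ exactly when $r \in \Sigma$.
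\end{proof}

\section{Hereditarily finitely based varieties}

In this section $F$ has free generators $x_{i,s}$ with $i \in \{1,2\}$ and $s \in \Q$, and $\Gamma = \Aut(\Q, \leqslant)$ acts on the second index. For a finite subset $S \subseteq \Q$, let $\rho_S$ be the endomorphism of $F$ which fixes $x_{i,s}$ for $s \in S$ and sends the other generators to $1$. A \textit{cross commutator} is an element $[x_{i,s}, x_{j,t}]$ with $s \neq t$.

\subsection{Products of Heisenberg groups}

Let $H$ be the quotient of $F/\gamma_3F$ by the subgroup generated by the cross commutators. It is the restricted direct product, over $s \in \Q$, of integral Heisenberg groups with central generators $c_s = [x_{1,s}, x_{2,s}]$. Let $k$ be a commutative Noetherian ring, and let $Q$ be the free $k[H]$-module with basis $\xi_{i,s}$. The group $\Gamma$ acts semilinearly on $Q$. So does $\rho_S$, if we let it fix $\xi_{i,s}$ for $s \in S$ and kill the other basis elements.

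\begin{lemma} \label{Heisenberg}
The submodules of $Q$ which are invariant under $\Gamma$ and under all $\rho_S$ satisfy the ascending chain condition.
\end{lemma}

\begin{proof}
The ring $k[H]$ is free over the central subring $Z = k[c_s^{\pm 1} \mid s \in \Q]$ on the monomials $\prod_s x_{1,s}^{a_s}x_{2,s}^{b_s}$. Multiplying two monomials adds their exponents, up to a unit of $Z$. A \textit{term} is an element $\mu\xi_{i,s}$, where $\mu$ is a monomial with nonnegative exponents. Let $Q^+$ be the $Z$-span of the terms. Every element of $Q$ is carried into $Q^+$ by a suitable monomial, so a submodule $K$ is determined by $K \cap Q^+$.

Order the indices $(i,s)$ first by $s$ and then by $i$. Compare two terms first by the index of $\xi$, and then by the exponent at the largest index where their monomials differ. This total order is preserved by $\Gamma$ and by adding a fixed nonnegative exponent vector. It is a well-order on the terms whose indices lie in $\{1,2\} \times S$, for each finite $S$. Moreover, $\rho_S$ sends each term to zero or to a term which is not larger.

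Let $K$ be a submodule as in the statement. For a term $\tau$, let $L_K(\tau)$ be the ideal of $Z$ formed by the coefficients of $\tau$ in those elements of $K \cap Q^+$ which involve no larger term. Then
\[
\ini(K) = \bigoplus_\tau L_K(\tau) \, \tau
\]
can be regarded as a $\Gamma$-invariant submodule of the free module with basis $\xi_{i,s}$ over the commutative polynomial ring $Z[X_{i,s}]$. This ring is a $\Gamma$-equivariant quotient of a polynomial ring over $k$ with four variables for each $s$. The free module is discrete, and it is generated by $\xi_{1,0}$ and $\xi_{2,0}$ over the skew group ring. By Theorem \ref{LPY}, it suffices to show that $K \subseteq K'$ and $\ini(K) = \ini(K')$ imply $K = K'$.

If not, then for some finite $S$ there is an element $v' \in (K' \setminus K) \cap Q^+$ fixed by $\rho_S$. For this $S$, choose $v'$ so that its largest term $\tau$ is as small as possible, and let $c \in Z$ be the coefficient of $\tau$. There is $v \in K \cap Q^+$ equal to $c\tau$ plus a combination of smaller terms. Since $\rho_S$ fixes $c\tau$, the element $\rho_S(v) \in K$ has the same form. Then $v' - \rho_S(v)$ contradicts the choice of $v'$.
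\end{proof}

\subsection{The coprime case}

\begin{proof}[Proof of Theorem \ref{main 2}]
Put $e = e(\fW)$.

\textbf{The only if direction.} If a prime $p$ divides both $m$ and $e$, then $\fA_p\fW \subseteq \fA_m\fW$, and Theorem \ref{main 1} applies.

\textbf{The if direction.} Every subvariety of $\fW$ is finitely based by \cite{Ly}. So we may assume that $m \neq 1$, and then $e \geqslant 1$. Let $G = F/N$ be the free group of $\fW$. Given a finite basis of $\fW$, the $m$-th powers of its words and their pairwise commutators, written in disjoint variables, form a finite basis of $\fA_m\fW$. Thus it suffices to prove the ascending chain condition for fully invariant subgroups of $F/N'N^m$. The images in $G$ of such a chain stabilize by \cite{Ly}, so we need only consider subgroups of $N/N'N^m$.

Let $k = \Z[\zeta]/m\Z[\zeta]$, where $\zeta$ is a primitive complex $e$-th root of unity. This ring is Noetherian and free over $\Z/m\Z$, and $e$ is invertible in it. Let $\Delta$ be the augmentation ideal of $\Z[F]$, and put
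\[
P = k[G] \otimes_{\Z[F]} \Delta.
\]
This is a free $k[G]$-module on the elements $\xi_{i,s} = 1 \otimes (x_{i,s} - 1)$, and the endomorphisms of $F$ act semilinearly on it.

The map $w \mapsto 1 \otimes (w-1)$ embeds the $G$-module $N/N'$ in $\Z[G] \otimes_{\Z[F]} \Delta$, with cokernel the augmentation ideal of $\Z[G]$; see \cite[Proposition II.5.4]{Br}. This cokernel is a free abelian group, so $k \otimes_{\Z} N/N'$ embeds in $P$. Since $k$ is free over $\Z/m\Z$, distinct fully invariant subgroups contained in $N/N'N^m$ span distinct submodules of $P$. These submodules are invariant under all endomorphisms of $F$. We prove the ascending chain condition for all submodules with this invariance.

Let $\bar{P}$ be the quotient of $P$ by the sum of the submodules $(c-1)P$, where $c$ runs over the cross commutators. It is a quotient of $Q$, compatibly with $\Gamma$ and with all $\rho_S$. By Lemma \ref{Heisenberg}, it is enough to show that two invariant submodules $K \subseteq K'$ of $P$ with the same image in $\bar{P}$ are equal.

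Fix a finite subset $S \subseteq \Q$, and use the subscript $S$ for images under $\rho_S$. Thus $K_S = K \cap P_S$ and $K'_S = K' \cap P_S$. By Lemma \ref{commutator subgroup}, $G_S'$ is the finite central subgroup $\Lambda^2(\Z^{2|S|}) \otimes \Z/e\Z$ of $G_S$. For each homomorphism $\lambda: G_S' \to \Z/e\Z$, put
\[
\varepsilon_\lambda = \frac{1}{|G_S'|} \sum_{g \in G_S'} \zeta^{-\lambda(g)} g \in k[G_S].
\]
Then $\sum_\lambda \varepsilon_\lambda = 1$, and $g\varepsilon_\lambda = \zeta^{\lambda(g)}\varepsilon_\lambda$ for $g \in G'_S$. Call $\lambda$ \textit{standard} if it vanishes on the cross commutators with indices in $S$.

Take $v' \in K'_S$. By assumption, $v' = v + \sum_j (h_j - 1)q_j$ with $v \in K$, $q_j \in P$, and cross commutators $h_j$. Apply $\rho_S$, which fixes $v'$ and sends each $h_j$ to $1$ or to a cross commutator with indices in $S$. Multiplying by $\varepsilon_\lambda$ for a standard $\lambda$ gives $\varepsilon_\lambda v' = \varepsilon_\lambda \rho_S(v)$. Hence
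\begin{equation} \label{components}
\varepsilon_\lambda K'_S \subseteq K_S
\end{equation}
for every standard $\lambda$.

An arbitrary $\lambda$ lifts to an integral alternating form on $\Z^{2|S|}$. Such a form is an orthogonal sum of forms on sublattices of rank two. So an element of $\mathrm{GL}_{2|S|}(\Z)$ carries $\lambda$ to a standard homomorphism. Lift this element to an automorphism of $F_S$, and extend it to $F$ by fixing the other generators. This automorphism preserves $K_S$ and $K'_S$ and permutes the elements $\varepsilon_\lambda$ accordingly. Therefore \eqref{components} holds for every $\lambda$. Summing over $\lambda$ gives $K'_S = K_S$, and since $S$ is arbitrary, $K' = K$.
\end{proof}

\end{document}
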